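\documentclass{llncs}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{cite}

\newcommand\vp{\ensuremath{\mathsf{VP}}}
\newcommand\vnp{\ensuremath{\mathsf{VNP}}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Log-concave sums of products of sparse polynomials can have superpolynomial degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
Let $f=\sum_{i=0}^d a_iX^i$ have nonnegative coefficients with $a_i^2>\tau a_{i-1}a_{i+1}$ for $0<i<d$, and suppose that $f$ is a sum of $k$ products of $m$ polynomials with at most $t$ monomials each. Garc\'{\i}a-Marco, Koiran and Tavenas proved that $d\leq kmt$ when $\tau=d^{2d}$ and the factors have nonnegative coefficients. They proposed to separate $\vp$ from $\vnp$ by bounding $d$ polynomially in $k$, $t$ and $2^m$ for factors of arbitrary sign. We show that no such bound exists. For every $\eps>0$ there is a constant $m$ such that every large degree $d$ is attained, for every $\tau$, with $k,t\leq d^{\eps}$. The construction rests on the non-rigidity of the Fourier matrix, and it reproduces their candidate hard polynomial up to an exponentially small relative error in each coefficient.

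We also prove $d\leq (2kt)^{\mathcal O(\log m)}$ when $\tau=d^{2d}$, for a class of signed representations which contains both theirs and ours.
\end{abstract}

\section{Introduction}\label{introduction}

Let $f=\sum_{i=0}^d a_iX^i$ be a polynomial of degree $d$ with nonnegative coefficients. We call $f$ {\em $\tau$-log-concave} if
\begin{equation}\label{logconcave}
a_i^2>\tau\, a_{i-1}a_{i+1}\quad\text{for all } i\in\{1,\ldots,d-1\}.
\end{equation}
For positive coefficients, this notion is tied to real roots in both directions. By Newton's inequalities~\cite{HLP}, a polynomial with only real roots is $1$-log-concave. By a theorem of Hutchinson~\cite{Hutchinson}, later found again by Kurtz~\cite{Kurtz}, a $4$-log-concave polynomial has $d$ distinct real roots.

Garc\'{\i}a-Marco, Koiran and Tavenas~\cite{GKT} studied log-concave polynomials of the form
\begin{equation}\label{sumprod}
f=\sum_{i=1}^k\prod_{j=1}^m f_{i,j},
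\end{equation}
where each $f_{i,j}$ has at most $t$ monomials. Counting monomials gives $d\leq kt^m$. For factors with nonnegative coefficients they obtained $d=\mathcal O(km^{2/3}t^{2m/3}\log^{2/3}(kt))$ when $\tau=4$, and $d\leq kmt$ when $\tau=d^{2d}$. Their real target was the case of arbitrary signs. They showed that a bound polynomial in $k$, $t$ and $2^m$, for either value of $\tau$, would imply $\vp\neq\vnp$, and they put this forward as a route to the separation. Our main result is that there is no such bound.

\begin{theorem}\label{main}
For every $\eps>0$ there is an integer $m$ with the following property. For every sufficiently large $d$ and every $\tau>0$, there is a $\tau$-log-concave polynomial $f$ of degree $d$ with positive integer coefficients such that
$$f=\sum_{i=1}^k\pm\prod_{j=1}^m f_{i,j},$$
where $k\leq d^{\eps}$ and each $f_{i,j}\in\N[X]$ has at most $d^{\eps}$ monomials.
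\end{theorem}

This excludes every bound of the form $C(m)(kt)^{\mathcal O(1)}$, whatever the function $C$ and however fast $\tau$ grows with $d$. Grouping the products by sign shows that a single subtraction is enough. We derive Theorem~\ref{main} from a more precise bivariate statement.

\begin{theorem}\label{parabola}
For every $\eps>0$ there are positive integers $m,\kappa$ such that, for every sufficiently large $d$, some polynomial
$$P(X,Y)=\sum_{i=0}^d X^iY^{\kappa i^2}\bigl(1+YJ_i(Y)\bigr),\qquad J_i\in\N[Y],\quad J_i(1)\leq d^{m+1},$$
has the form~{\rm(\ref{sumprod})} with $f_{i,j}\in\Q[X,Y,Y^{-1}]$ and $k,t\leq d^{\eps}$.
\end{theorem}

Here is the idea. If $i$ is written with a constant number of digits in a large base, then $i^2$ is a quadratic form in which any two digits interact. A sparse factor can depend on only a small fraction of the digits, and the outer sum can account for only a few linear forms in them. In Section~\ref{squaring} we show that, modulo a few linear forms, each digit depends on few more significant digits, even after taking the transitive closure. In Section~\ref{construction} we let several factors choose the same digit independently. The convexity of the square then pushes every term in which they disagree above the parabola.

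In Section~\ref{upper} we limit what such constructions can achieve. Call a representation~(\ref{sumprod}) {\em positive} if its factors can be written as $f_{i,j}=\sum_{\alpha=1}^t c_{i,j,\alpha}X^{e_{j,\alpha}}$, with exponents independent of $i$, in such a way that
\begin{equation}\label{positive}
T(\alpha_1,\ldots,\alpha_m):=\sum_{i=1}^k\prod_{j=1}^m c_{i,j,\alpha_j}\geq 0\quad\text{for all }\alpha_1,\ldots,\alpha_m.
\end{equation}
Repeated exponents and zero coefficients are allowed. A representation with nonnegative factors becomes positive when $t$ is replaced by $kt$, and the representations that we construct are positive. All logarithms are in base~2.

\begin{theorem}\label{bound}
If a $d^{2d}$-log-concave polynomial of degree $d$ has a positive representation with $m\geq2$, then $d\leq 5mt\,k^{3\lceil\log m\rceil+2}$.
\end{theorem}

Section~\ref{complexity} applies these results to the candidate hard polynomial of~\cite{GKT}.

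\section{A sparse identity for squaring}\label{squaring}

We need one external result, the non-rigidity of the Fourier matrix $F_N=(e^{2\pi \mathrm{i}uv/N})_{0\leq u,v<N}$.

\begin{theorem}[Dvir--Liu {\cite[Section 1.3]{DL}}]\label{nonrigid}
There are constants $c_1,c_2>0$ such that, for every $\delta>0$ and every sufficiently large $N$, one can write $F_N=E+R$ over $\mathbb C$, where $E$ has at most $N^{\delta}$ nonzero entries in each row and each column, and $R$ has rank at most $N/\exp(\delta^{c_1}(\log N)^{c_2})$.
\end{theorem}

We use only that the rank is at most $N/\log^2N$ for large $N$. The entries of $E$ and $R$ may be taken algebraic. Indeed, once the positions allowed in $E$ are fixed, the rank condition is a system of polynomial equations with algebraic coefficients, and the Nullstellensatz applies.

For $x=(x_0,\ldots,x_{M-1})$ we write $x(y)=\sum_l x_ly^l$. Given a divisor $e$ of $M$, we cut the indices into {\em blocks} of $e$ consecutive integers. A quadratic or bilinear form {\em links} two blocks if one of its monomials involves a variable from each.

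The first lemma passes from the Fourier matrix to convolution, as in~\cite{DL}. The blocks serve to bring the result back from a number field to $\Q$.

\begin{lemma}\label{product}
Suppose that $F_{2b}=E+R$ over a number field $\K$ of degree $e$, where $E$ has at most $\sigma$ nonzero entries in each row and column and $R$ has rank at most $r$. Then there are a subspace $U_b\subseteq\Q^{be}$ of codimension at most $2re$ and a bilinear form $\Pi_b(x,x')$, whose coefficients are polynomials in $\Q[y]$ of degree less than $2be$, such that
$$\Pi_b(x,x')=x(y)\,x'(y)\quad\text{for all }x,x'\in U_b.$$
Moreover, $\Pi_b$ links each block of either argument to at most $\sigma^2$ blocks of the other.
\end{lemma}
\begin{proof}
Write $x(y)=\sum_{u<b}y^{ue}x^{(u)}(y)$ with $\deg x^{(u)}<e$, and likewise for $x'$. Then
$$x(y)x'(y)=\sum_{v=0}^{2b-2}y^{ve}p_v(y),\qquad p_v:=\sum_{u+u'=v}x^{(u)}x'^{(u')}.$$
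Let $\theta_1$ generate $\K$ over $\Q$, and let $\theta_2=\theta_1+1$. These two numbers have different traces, so their minimal polynomials are coprime. Hence $p\mapsto(p(\theta_1),p(\theta_2))$ is a $\Q$-linear bijection from the rational polynomials of degree less than $2e$ onto $\K^2$.

For $\nu=1,2$, let $\xi_\nu\in\K^{2b}$ be the vector $(x^{(u)}(\theta_\nu))_{u<b}$ padded with zeros, and define $\xi'_\nu$ from $x'$ in the same way. The conditions $R\xi_1=R\xi_2=0$ define a subspace $U_b$ of codimension at most $2re$. Denote by $\circ$ the coordinatewise product. For $x,x'\in U_b$, the convolution theorem gives
$$\bigl(p_v(\theta_\nu)\bigr)_v=F_{2b}^{-1}(F_{2b}\xi_\nu\circ F_{2b}\xi'_\nu)=F_{2b}^{-1}(E\xi_\nu\circ E\xi'_\nu).$$
For arbitrary $x,x'$, let $\tilde p_v$ be the rational polynomial of degree less than $2e$ whose values at $\theta_1,\theta_2$ are given by the last expression. Set $\Pi_b=\sum_{v=0}^{2b-2}y^{ve}\tilde p_v$. This form is $\Q$-bilinear, has degree less than $2be$ in $y$, and equals $x(y)x'(y)$ on $U_b\times U_b$. It links blocks $u$ and $u'$ only if some row of $E$ is nonzero in both columns $u$ and $u'$. Given one of them, there are at most $\sigma^2$ choices for the other. \qed
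\end{proof}

We call a quadratic form {\em dominated} if it can be written as
\begin{equation}\label{dominated}
Q(x)=\sum_{l}y^{2l}x_l^2+\sum_{l>l'}A_{l,l'}(y)\,x_lx_{l'},\qquad A_{l,l'}\in\Q[y],\quad\deg A_{l,l'}<2l.
\end{equation}
A set $V$ of indices is {\em closed} for $Q$ if $l'\in V$ and $A_{l,l'}\neq0$ imply $l\in V$. The form $x(y)^2$ is dominated, but its only closed set containing $0$ is the set of all indices. A few linear equations change this completely.

\begin{proposition}\label{shallow}
For every power of two $h\geq2$ there are an integer $M$, a dominated form $Q$ in $M$ variables and a subspace $U\subseteq\Q^M$ of codimension at most $2M/h$ such that:
\begin{itemize}
\item[(i)] $Q(x)=x(y)^2$ for all $x\in U$;
\item[(ii)] the indices are covered by closed sets $V_1,\ldots,V_m$ of size at most $M/h$.
\end{itemize}
\end{proposition}
\begin{proof}
Put $\delta=1/(8h)$. Let $B$ be a power of two, large enough in terms of $h$ for the estimates below, and let $b_0$ be the least power of two with $b_0\geq B^{\delta}$. For each power of two $b$ with $b_0\leq b\leq B/4$, Theorem~\ref{nonrigid} gives a decomposition of $F_{2b}$ with
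$$\sigma\leq B^{\delta},\qquad r\leq \frac{2b}{(\delta\log B)^2}.$$
Let $\K$ be a number field containing the entries of all these decompositions, and let $e$ be its degree. We take $M=Be$, so that there are $B$ blocks, numbered from $0$.

\medskip
{\em Step 1: each block is linked to few others.} We separate near and far pairs of blocks, as in the fast multipole method~\cite{GrRo}. Call a pair $u\geq u'$ {\em near} if $\lfloor u/b_0\rfloor-\lfloor u'/b_0\rfloor\leq1$. For any other pair, let $b$ be the largest power of two with $\lfloor u/b\rfloor-\lfloor u'/b\rfloor\geq2$. Then $b_0\leq b\leq B/4$, and this difference is $2$ or $3$. The pairs that are not near are thus partitioned into rectangles $I\times I'$. Here $I$ and $I'$ are dyadic intervals of $b$ blocks, whose first blocks $u_0,u_0'$ satisfy $u_0-u_0'\in\{2b,3b\}$. Each interval occurs in at most four rectangles.

Let $x_I\in\Q^{be}$ be the part of $x$ in $I$, indexed from $0$. The rectangle $I\times I'$ contributes $2y^{(u_0+u_0')e}x_I(y)x_{I'}(y)$ to $x(y)^2$. We replace this contribution by
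$$2y^{(u_0+u_0')e}\,\Pi_b(x_I,x_{I'}),$$
and we keep the terms coming from near pairs. Call the resulting form $Q'$. The new coefficients have degree less than $(u_0+u_0'+2b)e\leq2u_0e$, and every index $l$ in $I$ is at least $u_0e$. So $Q'$ is dominated. It links each block to at most
$$3b_0+4B^{2\delta}\log B\leq B^{3\delta}$$
blocks.

Let $U'$ be defined by the conditions $x_I\in U_b$, for all the above values of $b$ and all dyadic intervals $I$ of $b$ blocks. By Lemma~\ref{product}, $Q'(x)=x(y)^2$ on $U'$. The codimension of $U'$ is at most
$$\sum_b\frac Bb\cdot\frac{4be}{(\delta\log B)^2}\leq\frac{4M}{\delta^2\log B}\leq\frac Mh.$$

\medskip
{\em Step 2: increasing chains of links are short.} Cut the indices into $h$ consecutive {\em windows} of length $W=M/h$. Note that $W$ is a multiple of $e$. Let $U''$ be defined by the $W$ equations
$$x_p+x_{p+W}+\cdots+x_{p+(h-1)W}=0,\qquad 0\leq p<W.$$
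In every term $A_{l,l'}x_lx_{l'}$ of $Q'$ with $l>l'$ in the same window, substitute
$$x_{l'}\ \longmapsto\ -\sum_{l''\equiv l'\ (\mathrm{mod}\ W),\ l''\neq l'}x_{l''}.$$
The resulting form $Q$ agrees with $Q'$ on $U''$. Hence (i) holds for $U=U'\cap U''$, which has codimension at most $2M/h$.

A new monomial $x_lx_{l''}$ has its two indices in different windows, and its coefficient has degree less than $2l\leq2\max(l,l'')$. Therefore $Q$ is dominated, and {\em every} off-diagonal term of $Q$ joins two different windows. A given block gains at most $(h-1)B^{3\delta}$ links as the block of $l$, and at most as many as the block of $l''$. So $Q$ links each block to at most $2hB^{3\delta}\leq B^{4\delta}$ blocks.

Take $m=B$. Let $V_j$ be the union of the blocks that can be reached from block $j-1$, in zero or more steps, by following links to strictly higher windows. This set is closed. Such a path has at most $h-1$ steps, so $V_j$ consists of at most $hB^{4\delta h}=hB^{1/2}\leq B/h$ blocks. This proves (ii). \qed
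\end{proof}

\section{From the identity to log-concave polynomials}\label{construction}

Fix $h$, and take $M,Q,U,V_1,\ldots,V_m$ from Proposition~\ref{shallow}. In this section, constants may depend on these data but not on $d$.

Let $g_1,\ldots,g_D$ be independent integer linear forms defining $U$, where $D\leq2M/h$. A rational quadratic form which vanishes on $U$ lies in the ideal generated by the $g_r$, as one sees by completing them to a coordinate system. Applying this to the coefficient of each power of $y$, we get an identity
\begin{equation}\label{identity}
x(y)^2=Q(x)+\sum_{r=1}^D g_r(x)\mu_r(x),
\end{equation}
valid for all $x$, where the $\mu_r$ are linear forms with coefficients in $\Q[y]$. We fix the following constants:
\begin{itemize}
\item a common denominator $\kappa$ for all the rational numbers occurring in $Q$ and the $\mu_r$;
\item a number $C\geq1$ with $|A_{l,l'}(y)|\leq Cy^{2l-1}$ for all $l>l'$ and $y\geq1$;
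\item an integer $\Lambda\geq4CMm$;
\item for each index $l$, positive integers $\omega_{j,l}$, one for each $j$ with $l\in V_j$, whose sum is $m$.
\end{itemize}

From now on $y\geq\Lambda$ is an integer. Let $n_0,\ldots,n_{M-1}$ be integers with $1\leq n_l\leq y/\Lambda$. A {\em configuration} $\alpha=(\alpha_1,\ldots,\alpha_m)$ consists of integer vectors $\alpha_j=(\alpha_{j,l})_{l\in V_j}$ with $0\leq\alpha_{j,l}<n_l$. It is {\em consistent} if, for each $l$, the value $\alpha_{j,l}$ does not depend on $j$.

Define $z^{(j)}\in\Z^M$ by $z^{(j)}_l=\omega_{j,l}\alpha_{j,l}$ for $l\in V_j$ and $z^{(j)}_l=0$ otherwise. Put $z=\sum_jz^{(j)}$. Thus $\bar\alpha_l:=z_l/m$ is a weighted average of the copies of digit $l$. Finally, set
$$Q_j(\alpha_j)=m\sum_{l'\in V_j}\omega_{j,l'}\,\alpha_{j,l'}\Bigl(y^{2l'}\alpha_{j,l'}+\sum_{l>l'}A_{l,l'}(y)\,\alpha_{j,l}\Bigr).$$
This is well defined because $V_j$ is closed.

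\begin{lemma}\label{copies}
We have $\sum_jQ_j(\alpha_j)\geq Q(z)$, with equality if and only if $\alpha$ is consistent.
\end{lemma}
\begin{proof}
Since $z=m\bar\alpha$ and $\sum_j\omega_{j,l}=m$, the difference $\sum_jQ_j(\alpha_j)-Q(z)$ equals
$$m\sum_ly^{2l}\sum_{j:\,l\in V_j}\omega_{j,l}(\alpha_{j,l}-\bar\alpha_l)^2
+m\sum_{l>l'}A_{l,l'}(y)\sum_{j:\,l'\in V_j}\omega_{j,l'}\,\alpha_{j,l'}(\alpha_{j,l}-\bar\alpha_l).$$
It vanishes when $\alpha$ is consistent. In general, let $\Delta_l=\max_j|\alpha_{j,l}-\bar\alpha_l|$. The copies are integers, so $\Delta_l=0$ if the copies of digit $l$ agree, and $\Delta_l\geq1/2$ otherwise. The first sum is at least $m\sum_ly^{2l}\Delta_l^2$. The second has absolute value at most
$$m\sum_l M\cdot Cy^{2l-1}\cdot m\cdot\frac y\Lambda\cdot\Delta_l\leq m\sum_ly^{2l}\frac{\Delta_l}4.$$
The difference is therefore at least $m\sum_ly^{2l}\Delta_l(\Delta_l-1/4)$, which is positive unless all the $\Delta_l$ vanish. \qed
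\end{proof}

By a {\em piece} we mean a set of the form
$$\Gamma=\{\rho+m\,x(y)\ :\ x\in\Z^M,\ 0\leq x_l<n_l\},$$
with $\rho\in\N$ and the $n_l$ as above. To a configuration for $\Gamma$ we attach the two numbers
\begin{align*}
i(\alpha)&=\rho+z(y),\\
w(\alpha)&=\rho^2+2\rho\,z(y)+\sum_jQ_j(\alpha_j)+\sum_rg_r(z)\mu_r(z).
\end{align*}
They have the following properties.
\begin{itemize}
\item[(a)] The number $\kappa w(\alpha)$ is an integer. By~(\ref{identity}) and Lemma~\ref{copies}, $w(\alpha)\geq i(\alpha)^2$, with equality exactly when $\alpha$ is consistent.
\item[(b)] The map $\alpha\mapsto i(\alpha)$ is a bijection from the consistent configurations onto $\Gamma$, because $n_l\leq y$.
\item[(c)] For every $\alpha$ we have $\min\Gamma\leq i(\alpha)\leq\max\Gamma$, because $0\leq z_l\leq m(n_l-1)$.
\end{itemize}

\begin{lemma}\label{interpolation}
The polynomial $P_\Gamma=\sum_\alpha X^{i(\alpha)}Y^{\kappa w(\alpha)}$ has the form~{\rm(\ref{sumprod})} with $f_{i,j}\in\Q[X,Y,Y^{-1}]$, $k=\mathcal O(y^{2D})$ and $t\leq y^{M/h}$.
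\end{lemma}
\begin{proof}
There is an integer constant $C'$ such that $g(z):=(g_1(z),\ldots,g_D(z))$ always lies in $S=\{-C'y,\ldots,C'y\}^D$. Let $L=2C'y+1$ and $N=L^D$. For $s\in\Z^D$ put $\langle s\rangle=\sum_rs_rL^{r-1}$. This additive map sends $S$ bijectively onto $N$ consecutive integers. For $s\in S$ define
$$G_{j,s}=\sum_{\alpha_j}X^{z^{(j)}(y)}\;Y^{\kappa\left(2\rho z^{(j)}(y)+Q_j(\alpha_j)+\sum_rs_r\mu_r(z^{(j)})\right)}\;Z^{\langle g(z^{(j)})\rangle}.$$
This sum has at most $y^{|V_j|}\leq y^{M/h}$ terms. The coefficient of $Z^{\langle s\rangle}$ in $\prod_jG_{j,s}$ collects exactly the configurations with $g(z)=s$. Since the $\mu_r$ are linear,
$$P_\Gamma=X^\rho Y^{\kappa\rho^2}\sum_{s\in S}\,[Z^{\langle s\rangle}]\prod_{j=1}^mG_{j,s}.$$
The exponents of $Z$ in each product lie among $N$ consecutive integers. By interpolation, the required coefficient is a rational linear combination of the values of the product at $Z=1,\ldots,N$. We absorb the scalars and the monomial $X^\rho Y^{\kappa\rho^2}$ into the first factor, and we obtain $N^2$ products. \qed
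\end{proof}

\begin{proof}[of Theorem~\ref{parabola}]
We may assume $\eps\leq1$. Choose a power of two $h>4/\eps$, and set $y=\lfloor d^{1/M}\rfloor+1$. Then $y^M>d$, and $y\geq\Lambda$ for large $d$.

We first partition $\{0,\ldots,d\}$ into a constant number of pieces. Write the integers in base $y$ with $M$ digits, and classify those smaller than $d$ by the highest digit in which they differ from $d$. Together with $\{d\}$, this gives at most $M+1$ classes. In each class the digits range independently over intervals of at most $y$ integers. Each such interval splits into at most $2m\Lambda$ arithmetic progressions of difference $m$ with at most $y/\Lambda$ terms. Choosing one progression for each digit gives a piece. So there are at most $(M+1)(2m\Lambda)^M$ pieces.

Let $P=\sum_\Gamma P_\Gamma$. By (c), all the exponents of $X$ lie in $\{0,\ldots,d\}$. By (a) and (b), the coefficient of $X^i$ contains $Y^{\kappa i^2}$ exactly once, and its other terms are higher powers of $Y$ with positive integer coefficients. Lemma~\ref{interpolation} gives
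$$k=\mathcal O(y^{4M/h})=\mathcal O(d^{4/h}),\qquad t=\mathcal O(d^{1/h}).$$
Both are at most $d^\eps$ for large $d$. The total number of configurations is $\mathcal O(d^{m/h})$, so $J_i(1)\leq d^{m+1}$ for large $d$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{main}]
For $0<q<1$, the coefficients of $P(X,q)$ are
\begin{equation}\label{coefficients}
a_i=q^{\kappa i^2}(1+\eta_i),\qquad0\leq\eta_i\leq d^{m+1}q.
\end{equation}
Hence $a_i^2/(a_{i-1}a_{i+1})\geq q^{-2\kappa}(1+d^{m+1}q)^{-2}$, which exceeds $\tau$ for small $q$. Take $q$ rational. The specializations of the $G_{j,s}$ at $Y=q$ and $Z=1,\ldots,N$ have nonnegative rational coefficients, so signs come only from the interpolation scalars. Multiplying all the factors by a common denominator gives the theorem. \qed
\end{proof}

\begin{remark}\label{ispositive}
This representation is positive in the sense of~(\ref{positive}). Index the terms of the $j$-th factor by the pairs $(\Gamma,\alpha_j)$, which multiplies $t$ by a constant. Then $T$ vanishes on tuples that mix different pieces. On the other tuples it equals $q^{\kappa w(\alpha)}$, up to a common positive factor.
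\end{remark}

\subsection*{Comparison with real roots and Newton polygons}

Koiran's real $\tau$-conjecture~\cite{Koi10a} asserts that a nonzero polynomial of the form~(\ref{sumprod}) has $(kmt)^{\mathcal O(1)}$ real roots. It holds on average~\cite{BB}, and Hrube\v{s}~\cite{Hrubes20} showed that it implies the analogous conjecture of~\cite{KPTT} for the edges of Newton polygons. Koiran, Portier and Rojas~\cite{KPR} asked whether some fixed field among $\R,\Q_2,\Q_3,\Q_5,\ldots$ admits such a bound on the number of roots. Theorem~\ref{parabola} rules out each of these worst-case bounds, and it does so with polynomials that split completely.

\begin{corollary}\label{split}
Given any finite set of primes, the polynomial $f$ of Theorem~\ref{main} can be chosen to have $d$ distinct roots in $\R$ and in $\Q_p$ for each $p$ in the set. The Newton polygon of the polynomial $P$ of Theorem~\ref{parabola} has at least $d$ edges.
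\end{corollary}
\begin{proof}
Let $q$ be the product of the given primes divided by a large power of another prime. Then $P(X,q)$ is $\max(\tau,4)$-log-concave, so it has $d$ distinct real roots. For $p$ in the set, $1+qJ_i(q)$ is a $p$-adic unit, so $a_i$ has valuation $\kappa i^2$. The $p$-adic Newton polygon therefore has $d$ lower edges of horizontal length one, and each gives a root in $\Q_p$. For the last claim, all the points $(i,\kappa i^2)$ are vertices. Negative powers of $Y$ in the factors can be cleared by translating the polygon. \qed
\end{proof}

Theorem~\ref{main} asks for more than the failure of these conjectures. A polynomial with many real roots, or a polygon with many vertices, may have a degree far larger than their number. Condition~(\ref{logconcave}) requires a vertex above {\em every} exponent. This is why we work with the exact square in a positional number system, and that is where the Fourier matrix enters.

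The closest earlier constructions that we know are the lower bounds for parametric shortest paths~\cite{Carstensen,MS,GaRa}, which Hrube\v{s} and Yehudayoff~\cite{HY} brought to the study of Newton polytopes. They give monotone branching programs rather than expressions of the form~(\ref{sumprod}). From them we borrow the device of repeating a coarse choice in several independent copies. The pattern of a few layers joined by sparse graphs in Proposition~\ref{shallow} was suggested by Fox's posets~\cite{Fox}.

\section{A degree bound for positive representations}\label{upper}

The proof of Theorem~\ref{bound} follows Gusfield's halving argument for parametric shortest paths~\cite{Gusfield}. In place of a shortest path we keep a well-conditioned basis, and we multiply bases together as in~\cite{AGKS}.

\begin{lemma}\label{bases}
Let $v_1,\ldots,v_K\in\R^k$ and let $e_1\leq\cdots\leq e_K$ be integers. Then $(0,\infty)$ can be cut into at most $kK$ intervals, each with a set $\mathcal B$ of at most $k$ indices, such that for every $x$ in the interval and every $\alpha$,
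$$x^{e_\alpha}v_\alpha=\sum_{\beta\in\mathcal B}\gamma_{\alpha\beta}(x)\,x^{e_\beta}v_\beta\quad\text{with }|\gamma_{\alpha\beta}(x)|\leq2^{kK}.$$
\end{lemma}
\begin{proof}
Start with a basis $\mathcal B$ of the span of the $v_\alpha$ which maximizes the volume of $(x^{e_\beta}v_\beta)_{\beta\in\mathcal B}$ for all small $x$. It exists because these volumes are monomials in $x$. By Cramer's rule, $|\gamma_{\alpha\beta}(x)|\leq1$ for small $x$.

We now let $x$ increase, and we keep all the coefficients bounded by $2^r$ after $r$ exchanges. Each $\gamma_{\alpha\beta}(x)$ is a constant multiple of $x^{e_\alpha-e_\beta}$. So when the bound is about to fail, some $\gamma_{\alpha\beta}$ with $e_\alpha>e_\beta$ has absolute value $2^r$. At that point we replace $\beta$ by $\alpha$. The new coefficients have the form
$$\gamma_{\alpha'\beta}/\gamma_{\alpha\beta}\qquad\text{or}\qquad\gamma_{\alpha'\beta'}-\gamma_{\alpha'\beta}\gamma_{\alpha\beta'}/\gamma_{\alpha\beta},$$
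so they are bounded by $2^{r+1}$. Each exchange increases the sum of the indices in $\mathcal B$. Hence there are at most $k(K-1)$ exchanges. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{bound}]
For $I\subseteq\{1,\ldots,m\}$ and $\alpha\in\{1,\ldots,t\}^I$, set
$$e(\alpha)=\sum_{j\in I}e_{j,\alpha_j},\qquad v_\alpha(x)=x^{e(\alpha)}\Bigl(\prod_{j\in I}c_{i,j,\alpha_j}\Bigr)_{1\leq i\leq k}.$$
We cut $(0,\infty)$ into $N_I$ intervals and select at most $k$ tuples for each of them. We require that, on each interval, every $v_\alpha(x)$ be a combination of the selected vectors with coefficients of $\ell_1$-norm at most $C_I$.

If $|I|=1$, Lemma~\ref{bases} gives $N_I\leq kt$ and $C_I\leq k2^{kt}$. If $I$ is the disjoint union of $I_1$ and $I_2$, the vectors for $I$ are coordinatewise products of vectors for $I_1$ and $I_2$. On each interval of the common refinement, we apply Lemma~\ref{bases} to the at most $k^2$ products of selected vectors. This gives
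$$N_I\leq k^3(N_{I_1}+N_{I_2}),\qquad C_I\leq k2^{k^3}C_{I_1}C_{I_2}.$$
Splitting evenly, we obtain for $I=\{1,\ldots,m\}$ values $N_I,C_I$ such that
$$kN_I\leq H:=mt\,k^{3\lceil\log m\rceil+2},\qquad\log(t^mC_I)\leq5mk^3t\leq5H.$$

Suppose that $d>5H$. Then $t^mC_I<d^d$. For $2\leq l\leq d-1$, let $x=\sqrt{a_{l-1}/a_{l+1}}$. By~(\ref{logconcave}) with $\tau=d^{2d}$,
$$a_{l'}x^{l'}<d^{-d}a_lx^l\quad\text{for all }l'\neq l.$$
The sum of the coordinates of $v_\alpha(x)$ is $T(\alpha)x^{e(\alpha)}$, and $a_{l'}$ is the sum of the nonnegative numbers $T(\alpha)$ with $e(\alpha)=l'$. Hence some tuple $\beta$ selected for the interval containing $x$ satisfies
$$a_lx^l\leq t^mC_I\,T(\beta)x^{e(\beta)}\leq t^mC_I\,a_{e(\beta)}x^{e(\beta)}.$$
This forces $e(\beta)=l$. At most $H$ tuples are selected in all, so $d-2\leq H$, a contradiction. \qed
\end{proof}

In particular, positive representations can achieve Theorem~\ref{main} only with $m\geq2^{\Omega(1/\eps)}$.

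\section{Applications to Complexity Theory}\label{complexity}

The candidate hard polynomial of~\cite{GKT} is
$$f_n=\sum_{i=0}^{d}2^{s\,i(d-i)}X^i,\qquad d=2^n-1,\quad s=n2^{n+1}.$$
It is $d^{2d}$-log-concave. It is shown in~\cite[Section 4]{GKT} that if $\vp=\vnp$, then $f_n$ has the form~(\ref{sumprod}) with $k,t=n^{\mathcal O(\sqrt n)}$ and $m=\mathcal O(\sqrt n)$. With nonnegative factors one needs $kmt\geq2^n-1$. Our results describe how much of this lower bound survives when signs are allowed.

\begin{corollary}\label{candidate}
\begin{itemize}
\item[(i)] For every $\eps>0$ there is an integer $m$ such that, for all large $n$, some real polynomial $\tilde f_n$ of degree $2^n-1$ has the form~{\rm(\ref{sumprod})} with $k,t\leq2^{\eps n}$, and each coefficient of $\tilde f_n$ is within a factor $1+2^{-2^n}$ of the corresponding coefficient of $f_n$.
\item[(ii)] Every positive representation of $f_n$ with $m\geq2$ satisfies $kmt\geq2^{\Omega(n/\log m)}$. In particular, none has $k,t=n^{\mathcal O(\sqrt n)}$ and $m=\mathcal O(\sqrt n)$.
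\end{itemize}
\end{corollary}
\begin{proof}
Take $\tilde f_n=P(2^{sd}X,2^{-s/\kappa})$. By~(\ref{coefficients}), its coefficients are $2^{si(d-i)}(1+\eta_i)$, where
$$0\leq\eta_i\leq2^{n(m+1)-n2^{n+1}/\kappa}\leq2^{-2^n}$$
for large $n$. This proves (i). Part (ii) follows from Theorem~\ref{bound}. \qed
\end{proof}

So an argument that sees the coefficients of $f_n$ only up to this precision cannot give a lower bound $kmt\geq2^{\Omega(n)}$ that is uniform in $m$. This applies to every argument based on log-concavity alone.

\section{Discussion}

Theorem~\ref{main} refutes the degree bound proposed in~\cite{GKT}. It does not give a short exact expression for $f_n$, and it does not exclude every bound that would separate $\vp$ from $\vnp$. A bound such as $d\leq(2kt)^{\mathcal O(\log m)}$ would still suffice, and Theorem~\ref{bound} proves it for positive representations. What remains uncontrolled is cancellation between different tuples $\alpha$ with the same exponent $e(\alpha)$. A proof of $\vp\neq\vnp$ has recently been announced (see the account in~\cite[Section 10]{Emmerich}); nothing in this paper depends on it.

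For positive representations, we have shown that the best exponent of $kt$ in a degree bound tends to infinity with $m$ and is $\mathcal O(\log m)$. We do not know its exact order of growth. Finally, our polynomials have only simple roots, so they say nothing about Hrube\v{s}'s proposal~\cite{Hrubes13} to bound the multiplicities of nonzero roots.

\end{document}
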